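\documentclass[a4paper,10pt,reqno]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[List colourings of simple hypergraphs]{List colourings of simple
  hypergraphs up to the shattering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{05C15, 05C65, 05D40}

\begin{abstract}
  We prove that every simple $r$-uniform hypergraph of maximum degree at
  most $(1-o(1))k^{r-1}\log(kr)$ has list chromatic number at most~$k$.
  Here $o(1)\to0$ as $r\to\infty$, and $2\le k\le\exp(r^{1/30})$. For
  fixed~$k$ the best previous bound, even for ordinary colourings, was
  $ck^{r-1}$, due to Kozik and Shabanov.

  The new bound is the degree at which the colourings of a random
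  hypergraph are expected to shatter, and for $k=2$ are known to do so. The
  proof gives a polynomial time algorithm that colours random hypergraphs
  up to this point. It follows also that a simple $r$-uniform hypergraph
  without Property~B has $\Omega(4^r\log^2r)$ edges.
\end{abstract}

\maketitle

\section{Introduction}

An $r$-{\em graph} is a hypergraph in which every edge has $r$ vertices. A
hypergraph is {\em simple} if no two of its edges share two vertices.
Suppose each vertex $v$ of a hypergraph $G$ has been given a list $L(v)$ of
$k$ colours. We look for a colouring in which every vertex uses its own
list and no edge is monochromatic. If there is one however the lists are
given, then $G$ is $k$-{\em choosable}. The least such $k$ is the {\em list
  chromatic number} $\chi_l(G)$, which goes back to Vizing~\cite{V} and to
Erd\H{o}s, Rubin and Taylor~\cite{ERT}. All our logarithms are natural.

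For simple $r$-graphs the degrees exert a strong influence on~$\chi_l$.
Saxton and Thomason~\cite{ST} showed that it is at least of order $\log d$
when the average degree is~$d$. M\'eroueh and Thomason~\cite{MT} found its
asymptotic value for random $r$-partite $r$-graphs, where this order is
attained, and they related their list colouring algorithm to Property~B
(that is, to $2$-colourability). We are concerned with the opposite
extreme, which for $k=2$ contains the degree form of the Property~B problem.
How large can $\Delta$ be, if every simple $r$-graph of maximum degree
$\Delta$ is to be $k$-choosable?

The local lemma was invented by Erd\H{o}s and Lov\'asz~\cite{EL} for
questions of this kind. It shows that $\Delta\le k^{r-1}/4r$ is enough,
with no need for simplicity. In the other direction, Kostochka and
R\"odl~\cite{KR} constructed simple $r$-graphs with $\Delta\le\lceil
rk^{r-1}\log k\rceil$ that are not $k$-colourable.

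When $r$ is fixed and $k$ is large, a logarithmic factor can be gained over
the local lemma. For triangle-free graphs this is a theorem of
Johansson~\cite{J}, sharpened by Molloy~\cite{M}, and for the chromatic
number of simple $r$-graphs it is due to Frieze and Mubayi~\cite{FM}.
Recently Dhawan, Methuku and Vo~\cite{DMV} reached the so-called shattering
threshold for $r$-graphs without short cycles, and improved the constant
for simple ones. None of these results says anything when $k$ is small.

When $k$ is fixed and $r$ is large, progress has come from recolouring
arguments, applied to ordinary colourings. Following work of
Szab\'o~\cite{Sz}, Kostochka and Kumbhat~\cite{KK} showed that $\Delta\le
k^{r-1}/r^{\epsilon}$ suffices for simple $r$-graphs. Kozik~\cite{K}
replaced $r^\epsilon$ by a multiple of $\log r$, and Kozik and
Shabanov~\cite{KS} reached $\Delta\le ck^{r-1}$ for a small constant~$c$.
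This is the natural limit of those arguments, for a reason given
in~\S\ref{sec:clauses}.

\subsection{List chromatic numbers}

Our main result is that there is a logarithmic gain for small $k$ too.

\begin{thm}\label{thm:main}
  For every $\epsilon>0$ there is a number $r_0$ such that the following
  holds. Let $r\ge r_0$ and let $2\le k\le\exp(r^{1/30})$. If $G$ is a
  simple $r$-graph of maximum degree at most
  $$
  (1-\epsilon)\,k^{r-1}\log(kr)\,,
  $$
  then $\chi_l(G)\le k$.
\end{thm}

In particular, maximum degree $(1-\epsilon)2^{r-1}\log r$ guarantees
Property~B. We prove something more general, Theorem~\ref{thm:clauses},
which covers correspondence colouring and satisfiability as well. For
example, suppose each clause of a formula has $r$ literals, and no two
clauses share two variables. Then the formula is satisfiable if each literal
appears at most $(1-\epsilon)2^{r-1}\log r$ times. The local lemma allows
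only $O(2^r/r)$ appearances.

Theorem~\ref{thm:main} bears on a second problem from~\cite{EL}, that of
finding the least number of edges in a simple $r$-graph that is not
$k$-colourable. The bound of~\cite{KS} shows this number to be at least of
order $k^{2r-4}$.

\begin{cor}\label{cor:edges}
  Let $k\ge2$ be fixed. A simple $r$-graph $G$ with $\chi_l(G)>k$ has at
  least $(1/2-o(1))k^{2r-4}\log^2r$ edges, where $o(1)\to0$ as
  $r\to\infty$.
\end{cor}

\subsection{Random hypergraphs}

The bound in Theorem~\ref{thm:main} is a familiar one. Random $r$-graphs
remain $2$-colourable up to average degree about $r2^{r-1}\log2$, as shown
by Achlioptas and Moore~\cite{AM}. However, Achlioptas and
Coja-Oghlan~\cite{AC} proved that at average degree $(1+o(1))2^{r-1}\log r$
the set of $2$-colourings shatters into many small pieces lying far apart.
This is widely thought to be the limit for efficient algorithms. For $k$
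colours the corresponding degree is predicted to be about
$k^{r-1}\log(kr)$; see~\cite{GDSZ}.

As far as we know, no efficient algorithm has been proved to $2$-colour
random $r$-graphs beyond average degree $O(2^r)$, the range handled by
Achlioptas, Kim, Krivelevich and Tetali~\cite{AKKT} (\cite{RK} has a recent
account). For random $r$-SAT the analogous gap was closed by
Coja-Oghlan~\cite{C}. Our proof closes it for colouring.

\begin{thm}\label{thm:random}
  For every $\epsilon>0$ there is a number $r_1$ such that the following
  holds. Fix $r\ge r_1$, $2\le k\le\exp(r^{1/30})$ and
  $d\le(1-\epsilon)k^{r-1}\log(kr)$. Let $G$ be a random $r$-graph on $n$
  vertices, each edge being present independently with probability
  $d/\binom{n-1}{r-1}$. Then, with probability tending to one as
  $n\to\infty$, $G$ is $k$-choosable, and a randomized algorithm colours it
  from any lists of size $k$ in expected polynomial time.
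\end{thm}

Thus the guarantee that Theorem~\ref{thm:main} gives for {\em every} simple
$r$-graph is as good as algorithms are expected to manage for random ones.
We do not claim that the theorem is best possible. For fixed $k$ a factor of
order $r/\log r$ still separates it from the examples of~\cite{KR}, and the
proof does not extend to arbitrary non-simple hypergraphs.

In~\S\ref{sec:clauses} we explain the idea of the proof, state
Theorem~\ref{thm:clauses} and collect two tools. The proof of that theorem
has three stages: a base colouring is chosen in~\S\ref{sec:base}, it is
improved by a recolouring algorithm in~\S\ref{sec:alg}, and the last faults
are removed in~\S\ref{sec:finish}. Theorem~\ref{thm:random} is derived
in~\S\ref{sec:random} and Corollary~\ref{cor:edges} in~\S\ref{sec:B}.

\section{Options and clauses}\label{sec:clauses}

We first describe where the bound comes from. Colour a simple $r$-graph of
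degree $wk^{r-1}$ at random, and consider moving a vertex $v$ to a new
colour~$c$. The move is unsafe if some edge at $v$ has all its other
vertices coloured~$c$. The number of such edges is roughly Poisson with
mean~$w$. The methods of~\cite{K,KS} mend a monochromatic edge by moving
one of its vertices, then mend the edges spoiled by this move, and so on.
Each repair calls for about $w$ more, so $w$ must be small.

But a proportion $\exp(-w)$ of the moves are safe, and so the vertices of
an edge have about $r(k-1)\exp(-w)$ safe moves between them. This number is
large whenever $w\le(1-\epsilon)\log(kr)$. Safe moves are also the basis of
Coja-Oghlan's algorithm~\cite{C}.

Two things stand in the way of using them. First, the moves interfere. An
excess of order $1/r$ in the frequency of a colour changes the effective
value of $w$ by a constant factor, so the colours must be kept in balance
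everywhere. We therefore move vertices whether or not they lie in
monochromatic edges, and we attempt each move with probability inversely
proportional to the chance that it is safe. (Compensation of this kind is
familiar from Johansson's method~\cite{J}.) All moves then happen at the
same rate. The old monochromatic edges are broken up, and no new ones form.

Secondly, the outcome at a vertex depends on far too many random choices
for the local lemma to apply. So we make most of the choices in advance.
After that, the algorithm pays attention only to the few edges that are
already nearly monochromatic. It leaves some monochromatic edges behind, but
these are so rare that they can all be mended at once. This last step is
very unlikely to fail at any given edge, and it is only this failure that
the local lemma has to prevent.

It is no harder to work in the following setting.

\begin{defn}\label{defn:clause}
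  Let $G$ be a simple hypergraph whose vertices have lists of size~$k$. An
  {\em option} at $v$ is a pair $(v,c)$ with $c\in L(v)$. A {\em clause}
  consists of one option at each vertex of some edge; we call these
  vertices the vertices of the clause. A {\em clause system} is a set of
  clauses in which any two on the same edge have no option in common. A
  colouring {\em violates} a clause if it uses all its options. The {\em
    load} of an option $x$ is $\sum_{e\ni x}k^{1-|e|}$, the sum being over
  the clauses $e$ of the system that contain~$x$.
\end{defn}

\begin{thm}\label{thm:clauses}
  For every $\epsilon>0$ there is a number $r_0$ such that the following
  holds. Let $r\ge r_0$ and $2\le k\le\exp(r^{1/30})$. Let $G$ be a simple
  hypergraph whose edges have between $r-4$ and $r$ vertices, with lists of
  size $k$ and a clause system in which every load is at most
  $(1-\epsilon)\log(kr)$. Then some colouring from the lists violates no
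  clause. For fixed $r$ and $k$, such a colouring can be found in expected
  polynomial time.
\end{thm}

Theorem~\ref{thm:main} follows by taking one clause for each edge and each
colour common to all its lists. The slight variation in edge sizes is
allowed for the sake of~\S\ref{sec:random}.

Until the end of~\S\ref{sec:finish} we work with a clause system as in the
theorem. We assume that $\epsilon<1/2$ and that $r$ is large in terms
of~$\epsilon$. Put
$$
Q=kr\,,\qquad \lambda=\log Q\,,\qquad w=(1-\epsilon)\lambda\,,
$$
so that $\log r\le\lambda\le2r^{1/30}$, and put
$$
m=\lceil\lambda^2\rceil\,,\qquad T=\lceil\lambda^7\rceil\,,\qquad
\delta=\lambda^{-3}\,,\qquad \theta=200\lambda/r\,,\qquad
\theta_t=(1+t/T)\theta
$$
for $0\le t\le T$. We write $e-x$ for $e\setminus\{x\}$.

Three facts will be used without comment. Each option is in at most
$wk^{r-1}$ clauses, and so each vertex is in at most $wk^r$. Two clauses
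containing the same option have no other vertex in common. Two vertices lie
together in at most $k$ clauses.

We use the local lemma in the following form.

\begin{lem}\label{lem:lll}
  Let independent random variables be attached to the vertices. Let
  $\mathcal B$ be a finite family of events, each $B\in\mathcal B$ being
  determined by the variables in a non-empty set $S(B)$. Suppose that, for
  some $0<\xi\le1/2$ and every vertex~$z$,
  $$
  \sum_{B:\,z\in S(B)}\Pr(B)\exp(2\xi|S(B)|)\le\xi\,.
  $$
  Then with positive probability no event of $\mathcal B$ occurs.
\end{lem}
\begin{proof}
  Put $\xi_B=\Pr(B)\exp(2\xi|S(B)|)\le1/2$. The product of $1-\xi_{B'}$
  over those $B'$ with $S(B')\cap S(B)\ne\emptyset$ is at least
  $\exp(-2\xi|S(B)|)$. So $\Pr(B)$ is at most $\xi_B$ times this product,
  which is the hypothesis of the general local lemma
  \cite[Lemma~5.1.1]{AS}.
\end{proof}

A large deviation of a long sum depends on too many variables to be used
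directly in Lemma~\ref{lem:lll}. The next lemma replaces it by events that
depend on few. It rests on the symmetric polynomial method of Schmidt,
Siegel and Srinivasan~\cite{SSS}, and is close to the fractional hitting
sets of Harris and Srinivasan~\cite{HS}.

\begin{lem}\label{lem:cover}
  Consider a finite product probability space with $Z$ points. For each
  factor $i$, let $X_i$ be a function of that factor with $0\le X_i\le b$,
  and suppose $\sum_i\E X_i\le\mu$. Let $M\in\mathbb N$ and $\nu>Mb$. Then
  the event $\sum_iX_i>\nu$ is contained in a union of events, each
  determined by $M$ factors, whose probabilities add up to at most
  $$
  2(1+\log Z)\bigl(\mu/(\nu-Mb)\bigr)^M\,.
  $$
\end{lem}
\begin{proof}
  Let $K=(1+\log Z)M!/(\nu-Mb)^M$. For each set $I$ of $M$ factors and each
  outcome on these factors, select the event that this outcome occurs with
  probability $\min\{1,K\prod_{i\in I}X_i\}$, all selections being
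  independent. At a point where $\sum_iX_i>\nu$ we have
  $M!\sum_I\prod_{i\in I}X_i\ge(\nu-Mb)^M$, so the point is left uncovered
  with probability at most $\exp(-1)/Z$. The probabilities of the selected
  events have expected sum at most $K\mu^M/M!$. Since $\exp(-1)+1/2<1$,
  Markov's inequality shows that some selection is as required.
\end{proof}

\section{A base colouring}\label{sec:base}

We are going to give each vertex a {\em base colour} from its list, and to
declare some vertices {\em loose}. The others are {\em fixed} and will keep
their base colours. Once this has been done we use the following terms.

\begin{defn}\label{defn:live}
  The option $(v,c)$ is {\em old} if $c$ is the base colour of~$v$, and
  {\em new} if $v$ is loose and $c$ is not its base colour. A set $e$ of
  options at distinct vertices is {\em live} if each of them is old or new.
  Let $s(e)$ be the number of new options in~$e$, and $a(e)$ the number of
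  old options in $e$ at loose vertices. A live clause $e$ is {\em near} if
  $s(e)\le m$, {\em far} if $m<s(e)\le\sqrt r$, and {\em remote} if
  $s(e)>\sqrt r$.
\end{defn}

Only live clauses can ever be violated. To measure how likely this is,
define
$$
W(e;\alpha,\beta)=\Bigl(\frac{\alpha}{k-1}\Bigr)^{s(e)}(1-\beta)^{a(e)}
$$
if $e$ is live, and $W(e;\alpha,\beta)=0$ if not. We need the cases
$$
W_t(e)=W\bigl(e;(1+\delta)\theta_t,(1-\delta)\theta_t\bigr)
\qquad\mbox{and}\qquad W^*(e)=W(e;6\theta,0)\,.
$$

A {\em cycle} of length $h\ge2$ consists of distinct clauses
$e_1,\ldots,e_h$ and distinct vertices $v_1,\ldots,v_h$, where $v_i$ is a
vertex of both $e_i$ and $e_{i+1}$ (subscripts modulo~$h$). The removal of
short cycles from a simple hypergraph by random sampling, as in part~(b)
below, goes back to Duke, Lefmann and R\"odl~\cite{DLR}.

\begin{lem}\label{lem:base}
  The base colours and loose vertices can be chosen so that
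  \begin{itemize}
  \item[(a)] every near or far clause $e$ has $a(e)\ge r/20$,
  \item[(b)] every cycle of live clauses of length at most $5T$ contains at
    least two remote clauses,
  \item[(c)] for every option $x$ and every $0\le t\le T$, the sum of
    $W_t(e-x)$ over the near clauses $e\ni x$ is at most $w+1$, and each
    term is at most $Q^{-7}$, and
  \item[(d)] for every option $x$, $\sum_{e\ni x}W^*(e-x)\le Q^{122}$.
  \end{itemize}
\end{lem}
\begin{proof}
  Choose the base colours uniformly and make each vertex loose with
  probability $1/10$, all independently. We shall list bad events whose
  absence implies (a)--(d). Each depends on at most $r^3$ vertices, and
  those depending on a given vertex $z$ will have total probability at most
  $\exp(-r/300)$. Lemma~\ref{lem:lll}, with $\xi=r^{-3}$, then finishes the
  proof.

  Consider a set of between $r-4-5T$ and $r$ options at distinct vertices.
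  As $5T+4\le\sqrt r$, the probability that all but at most $\sqrt r$ of
  them are old is at most
  \begin{equation}
    r^{\sqrt r}k^{-(r-4-5T-\sqrt r)}\le k^{-r}Q^{2\sqrt r}\,.
    \label{eqn:old}
  \end{equation}

  The first bad events are that a clause $e$ is near or far, and either
  $a(e)<r/20$ or all its vertices are loose. Looseness is independent of
  the base colours, so by~(\ref{eqn:old}) and Chernoff's inequality this has
  probability at most $2k^{-r}Q^{2\sqrt r}\exp(-r/100)$. The total over the
  clauses at $z$ is at most $\exp(-r/200)$. If these events are avoided
  then (a) holds. Moreover every near or far clause has a fixed vertex, so
  no other clause on the same edge is live.

  For (b), then, we need only consider cycles of length $3\le h\le5T$ whose
  clauses lie on distinct edges. The bad event is that all these clauses
  are live and at most one is remote. At most $(wk^r)^{h-1}r^hk$ such cycles
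  have $z$ as a vertex of~$e_1$, because there are at most $k$ choices for
  $e_h$ once $v_{h-1}$ and $v_h$ are known. Each clause shares fewer than
  $h$ vertices with the others, and on the unshared vertices the clauses
  behave independently. An option is old or new with probability less than
  $3/5$. So, by~(\ref{eqn:old}), the bad event has probability at most
  $h(k^{-r}Q^{2\sqrt r})^{h-1}(3/5)^{r-4-5T}$. The total at $z$ is at most
  $\exp(O(T\lambda\sqrt r))(3/5)^r\le\exp(-r/3)$.

  We turn to (c) and~(d). A single option is old and fixed, old and loose,
  or new with probabilities $9/10k$, $1/10k$ and $(k-1)/10k$ respectively.
  Hence, for $\alpha\ge\beta$,
  $$
  \sum_{e\ni x}\E\,W(e-x;\alpha,\beta)
  =\sum_{e\ni x}k^{1-|e|}\Bigl(1+\frac{\alpha-\beta}{10}\Bigr)^{|e|-1}
  \le w\exp\bigl(r(\alpha-\beta)/10\bigr)\,.
  $$
  For $W_t$ this is at most $w\exp(80\lambda^{-2})\le w+1/4$, and for $W^*$
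  it is at most $wQ^{120}\le Q^{121}$. The terms of each sum depend on
  disjoint sets of vertices, and the product space involved has $1+\log
  Z\le Q^r$.

  If (a) holds and $e$ is near, then $a(e-x)\ge r/25$, and so
  $W_t(e-x)\le Q^{-8(1-\delta)}\le Q^{-7}$. So for~(c) we apply
  Lemma~\ref{lem:cover} to the variables $W_t(e-x)$, replaced by zero when
  they exceed $b=Q^{-7}$, with $\mu=w+1/4$, $\nu=w+1$ and $M=r^2$. For~(d)
  we apply it to the variables $W^*(e-x)$, with $b=1$, $\mu=Q^{121}$,
  $\nu=Q^{122}$ and $M=r^2$. In both cases $\mu/(\nu-Mb)\le1-1/(2\lambda)$.
  The events supplied by the lemma are our remaining bad events. The vertex
  $z$ is involved in the sums of at most $Q^r$ options, so the total
  probability at $z$ is at most
  $2(T+2)Q^{2r}\exp(-r^2/(2\lambda))\le\exp(-r)$.
\end{proof}

We fix such a choice from now on. Note that, by (d), every vertex $z$
satisfies
\begin{equation}
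  \sum_{e\ {\rm at}\ z}W^*(e)\le Q^{123}\,.\label{eqn:crude}
\end{equation}
A near clause has $W^*(e)\ge Q^{-m}$, so there are at most $Q^{123+m}$ near
clauses at each vertex. It follows that the number of vertices that can be
reached from a given vertex, using at most $2T+1$ near clauses, is at most
\begin{equation}
  D=\exp(\lambda^{11})\,.\label{eqn:D}
\end{equation}

\section{A recolouring algorithm}\label{sec:alg}

The algorithm runs through the times $0,1,\ldots,T$, and as it does so some
new options {\em fire}. A new option is {\em held} from the time it fires,
and an old option is held until some new option at its vertex fires. Thus
each vertex always holds at least one option. At time~$0$ options fire
without any check; this supplies enough randomness for every move to have a
chance of being safe. Afterwards a near clause can prevent one of its
options from firing.

To keep events independent we also record, for each live clause $e$ and new
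option $x\in e$, what would happen if $e$ were not allowed to object
to~$x$. In that case we say that $x$ {\em fires for}~$e$. An option of $e$
is $e$-{\em held} if it is an old option that is held, or a new option that
has fired for~$e$.

\medskip
\paragraph*{{\bf Algorithm} for recolouring the loose vertices}
\begin{itemize}
\item Make each loose vertex {\em reserved} or {\em active}, with equal
  probability. Give each new option $x$ at an active vertex the {\em time}
  $t\in\{0,\ldots,T\}$ with probability $\rho_t(x)$, and with the remaining
  probability give it no time. All these choices are independent. The
  choices made at a vertex form its {\em role}.
\item An option with time $0$ fires at time~$0$, and also fires for every
  live clause containing it.
\item For $t=1,\ldots,T$ in turn, treat the options $x$ with time $t$ as
  follows.
  \begin{itemize}
  \item A near clause $f\ni x$ {\em blocks} $x$ if every option of $f-x$ is
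    $f$-held at time $t-1$. Call $x$ $e$-{\em ready} if no near clause other
    than $e$ blocks it.
  \item A near clause $f\ni x$ {\em stalls} $x$ if every option of $f-x$
    either is $f$-held at time $t-1$, or has time $t$ and is $f$-ready.
  \item The option $x$ fires if no near clause stalls it. It fires for $e$
    if no near clause other than $e$ stalls it.
  \end{itemize}
\end{itemize}

Blocking implies stalling, so an option with positive time that fires is
$e$-ready and fires for~$e$. In particular, an option of $e$ that is held
is also $e$-held.

It remains to specify the probabilities. Let $b_t(f,x)$ be the probability
that every option of $f-x$ is $f$-held at time $t-1$. This depends only on
$\rho_0,\ldots,\rho_{t-1}$. So, writing $\phi=\theta/(T(k-1))$, we can define
$$
\rho_0(x)=\frac{2\theta}{k-1}\qquad\mbox{and}\qquad
\rho_t(x)=2\phi\prod_{{\rm near}\ f\ni x}\bigl(1-b_t(f,x)\bigr)^{-1}
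\quad\mbox{for $t\ge1$}\,.
$$
Lemma~\ref{lem:prob} will show that these numbers add up to less than one.

Call a set $\mathcal C$ of live clauses a {\em bush} if at most one of them
is remote, and if every member can be reached from some central member in at
most two steps. Here a step passes between members that share a vertex. A
vertex of $\mathcal C$ is {\em unshared} if it lies in just one member. The
{\em history} of an unshared vertex, lying in the member $f$ say, is the
record of when the option of $f$ at that vertex is $f$-held, together with
its time and whether it is $f$-ready, if it is new.

\begin{lem}\label{lem:indep}
  A bush contains no cycle. The histories of its unshared vertices and the
  roles of its other vertices are mutually independent. They are determined
  by the roles of the vertices that can be reached from the bush using at
  most $2T$ near clauses.
\end{lem}
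\begin{proof}
  A bush with a cycle would have one of length at most five, contrary to
  Lemma~\ref{lem:base}(b). For each vertex $u$ of the bush $\mathcal C$, let
  $R(u)$ be the set of vertices that can be reached from $u$ using at most
  $2T$ near clauses outside~$\mathcal C$. These sets are pairwise disjoint.
  Indeed, two vertices of $\mathcal C$ are joined by at most five of its
  clauses, so an intersection would give a cycle of length at most
  $4T+5\le5T$ with at most one remote clause.

  Let $u$ be an unshared vertex, lying in $f\in\mathcal C$. Unravel the
  definitions in the algorithm. By induction on~$t$, the history of $u$ up
  to time $t$ depends only on the roles met by certain walks from $u$,
  which use at most $2t$ near clauses. These walks do not start with~$f$,
  and they never use the same clause or the same vertex twice in
  succession. (If the option of $f$ at $u$ is old, this is because $f$
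  contains no new option at~$u$.) By Lemma~\ref{lem:base}(b) such a walk
  cannot return to~$u$, and by the previous paragraph it cannot reach any
  other vertex of~$\mathcal C$. So the history is determined by the roles
  in~$R(u)$, and the lemma follows.
\end{proof}

The next lemma says that, thanks to the compensation built into $\rho_t$,
the colours stay in balance.

\begin{lem}\label{lem:prob}
  The algorithm is well defined. Let $e$ be a live clause, let $y\in e$ and
  let $0\le t\le T$. The probability that $y$ is $e$-held at time $t$ is at
  most $(1+\delta)\theta_t/(k-1)$ if $y$ is new, and at most
  $1-(1-\delta)\theta_t$ if $y$ is an old option at a loose vertex.
\end{lem}
\begin{proof}
  We use induction on~$t$. The near clauses at any one vertex form a bush,
  to which we apply Lemma~\ref{lem:indep} throughout. Let $t\ge1$ and let
  $x$ be a new option. By the induction hypothesis, $b_t(f,x)\le
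  W_{t-1}(f-x)$ for each near $f\ni x$. So Lemma~\ref{lem:base}(c) gives
  $b_t(f,x)\le Q^{-7}$ and
  $$
  \prod_{{\rm near}\ f\ni x}\bigl(1-b_t(f,x)\bigr)\ge\exp(-w-2)\,.
  $$
  Hence
  $$
  \rho_0(x)+\cdots+\rho_t(x)\le\frac{2\theta}{k-1}\bigl(1+\exp(w+2)\bigr)
  =O(\lambda Q^{-\epsilon})<1\,.
  $$

  By the definition of $\rho_t(x)$, the probability that $x$ has time $t$
  and is not blocked is exactly~$\phi$. The probability that it has time
  $t$ and is $e$-ready is at most $\phi/(1-Q^{-7})\le(1+\delta)\phi$. As
  $x$ has time $0$ with probability $\theta/(k-1)$, the first bound of the
  lemma follows by summing over the times up to~$t$.

  For the second bound we must show that few options are stalled without
  being blocked. Let $f\ni x$ be near. It has at most $m$ new options, and
  each of them has time $t$ and is $f$-ready with probability at most
  $2\phi\le(2/T)\theta_{t-1}/(k-1)$. So, given that $x$ has time~$t$, the
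  probability that $f$ stalls $x$ without blocking it is at most
  $$
  W_{t-1}(f-x)\bigl((1+2/T)^m-1\bigr)\le(3m/T)\,W_{t-1}(f-x)\,.
  $$
  These bounds add up, over $f$, to at most $4\lambda^{-4}$. The different
  clauses $f$ act independently, so $x$ fires at time $t$ with probability
  at least $(1-5\lambda^{-4})\phi\ge(1-\delta/2)\phi$.

  Now let $t\ge0$ and condition on a loose vertex being active. Its $k-1$
  new options then fire independently of each other, and each has fired by
  time $t$ with probability at least $(2-\delta)\theta_t/(k-1)$. So,
  unconditionally, its old option has ceased to be held by time $t$ with
  probability at least
  $$
  \tfrac12\bigl(1-\exp(-(2-\delta)\theta_t)\bigr)
  \ge(1-\delta/2)\theta_t-\theta_t^2\ge(1-\delta)\theta_t\,.
  $$
  The case $t=0$ of the induction needs only this paragraph and the value
  of~$\rho_0$.
\end{proof}

\begin{defn}\label{defn:fail}
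  A far clause $e$ {\em fails} if all its options are $e$-held at time~$T$.
  A near clause $e$ {\em fails} if all its options are $e$-held at time $T$
  and all its new options have time~$0$. Put $p(e)=W_T(e)$ if $e$ is far and
  $p(e)=Q^{-7}W_0(e)$ if $e$ is near.
\end{defn}

\begin{lem}\label{lem:fail}
  Let $e$ be near or far. If all its options are held at time $T$, then $e$
  fails. The probability that $e$ fails is at most $p(e)$.
\end{lem}
\begin{proof}
  Suppose all the options of $e$ are held at time~$T$. Then they are
  $e$-held. Suppose too that $e$ is near, and that its new option $x$ with
  the latest time has time $t\ge1$. The other options of $e$ are $e$-held at
  time $t-1$, except for those with time~$t$, which are $e$-ready. So $e$
  stalls~$x$, although $x$ fired. This proves the first assertion.

  The second follows from Lemmas~\ref{lem:indep} and~\ref{lem:prob} if $e$
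  is far. If $e$ is near, the probability is at most
  $$
  \Bigl(\frac{\theta}{k-1}\Bigr)^{s(e)}\bigl(1-2(1-\delta)\theta\bigr)^{a(e)}
  \le W_0(e)\exp\bigl(-(1-\delta)\theta a(e)\bigr)\le Q^{-7}W_0(e)\,,
  $$
  by Lemma~\ref{lem:base}(a).
\end{proof}

Observe that $W_T(e)\le2^{-s(e)}W^*(e)$, and that $p(e)\le W^*(e)$ always.
By Lemma~\ref{lem:base}(c) and~(d), every option $x$ therefore satisfies
\begin{equation}
  \sum_{{\rm near\ or\ far}\ e\ni x}2p(e)
  \le2(w+1)Q^{-7}+2^{1-m}Q^{122}\le Q^{-6}\,.\label{eqn:rare}
\end{equation}
This is what the algorithm has achieved. Failing clauses are rare, and
moves are about as likely to be safe as they were in a random colouring.

\section{Completing the colouring}\label{sec:finish}

No option at a reserved vertex ever fires, so a failing clause has old
options at all its reserved vertices. We mend each failing clause by moving
one of these vertices. The following definition lists the ways in which such
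a move might do harm.

\begin{defn}\label{defn:threat}
  A {\em threat} to a new option $x$ consists of a live clause $f\ni x$, a
  set $S$ of new options in $f-x$, and, for each $y\in S$, a near or far
  clause $g_y$ containing the old option at the vertex of~$y$. The threat
  is {\em realised} if every option of $(f-x)\setminus S$ is $f$-held at
  time~$T$ and if, for each $y\in S$, the vertex of $y$ is reserved and
  $g_y$ fails. It is {\em direct} if $f$ is near and $S=\emptyset$, {\em
    remote} if $f$ is remote, and {\em indirect} otherwise. Its {\em cost}
  is
  $$
  2\,W_T\bigl((f-x)\setminus S\bigr)\prod_{y\in S}2p(g_y)\,.
  $$
\end{defn}

\begin{lem}\label{lem:mend}
  Suppose that no remote threat is realised, and that every failing clause
  has a reserved vertex with a new option to which no threat is realised.
  Then some colouring violates no clause.
\end{lem}
\begin{proof}
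  Choose such an option for each failing clause. Colour each vertex by a
  chosen option if it has one, and otherwise by an option it holds at
  time~$T$. Suppose the clause $f$ is violated. Then $f$ is live. If it
  contains a chosen option~$x$, let $S$ be the set of its other chosen
  options, and for $y\in S$ let $g_y$ be a clause for which $y$ was chosen.
  This is a realised threat to~$x$, which is impossible.

  So all the options of $f$ are held at time~$T$. If $f$ is remote, then
  $f$ and $S=\emptyset$ form a realised remote threat to any new option
  of~$f$. Hence $f$ is near or far, and it fails by Lemma~\ref{lem:fail}.
  But then a vertex at which $f$ has an old option was given a new colour,
  and $f$ is not violated after all.
\end{proof}

\begin{lem}\label{lem:cost}
  \begin{itemize}
  \item[(a)] The indirect threats to a given new option have total cost at
    most~$Q^{-2}$.
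  \item[(b)] The threats (to all options) that have a given vertex $z$ in
    one of their clauses have total cost at most $Q^{251}$. The remote ones
    among them have total cost at most $2^{-\sqrt r}Q^{251}$.
  \end{itemize}
\end{lem}
\begin{proof}
  Let $\alpha=(1+\delta)\theta_T/(k-1)$ and $\gamma=3\theta/(k-1)$. Then
  $1/Q\le\alpha$ and $\alpha+Q^{-6}\le\gamma$, and
  $\gamma^{s(f)}=2^{-s(f)}W^*(f)$ for live~$f$. Fix $f$ and~$x$. Sum over
  the clauses $g_y$, using~(\ref{eqn:rare}), and then over~$S$. This shows
  that the threats with the given $f$ and $x$ have total cost at most
  \begin{equation}
    2\,W_T(f-x)(1+Q^{-6}/\alpha)^{s(f)-1}\le2\gamma^{s(f)-1}\,.
    \label{eqn:fx}
  \end{equation}
  If $f$ is near and we omit $S=\emptyset$, the bound becomes
  $$
  2\,W_T(f-x)\bigl((1+Q^{-5})^m-1\bigr)\le4mQ^{-5}\,W_T(f-x)\,.
  $$
  If $f$ is far, then~(\ref{eqn:fx}) is at most $2^{1-m}W^*(f-x)$. So (a)
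  follows from Lemma~\ref{lem:base}(c) and~(d).

  For (b), suppose first that $z$ is a vertex of~$f$. There are at most $r$
  choices for~$x$, and~(\ref{eqn:fx}) is at most $2Q\,2^{-s(f)}W^*(f)$.
  By~(\ref{eqn:crude}), these threats cost at most $2Q^{125}$ in all.

  Suppose next that $z$ is a vertex of some~$g_y$. The sum of $2p(g_y)$
  over the choices of $g_y$ is at most $2Q^{123}$, and there are at most
  $r$ choices for the vertex of~$y$. Now choose $f$ at this vertex, which
  determines~$y$, and choose $x$ in at most $r$ ways. The remaining factors
  of the cost add up, as in~(\ref{eqn:fx}), to at most
  $2\gamma^{s(f)-2}\le2Q^2\,2^{-s(f)}W^*(f)$. So these threats cost at most
  $4Q^{250}$ in all.

  In both cases we have discarded a factor $2^{-s(f)}$, which is less than
  $2^{-\sqrt r}$ for remote threats.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clauses}]
  Let $\Lambda=\lceil\lambda^{12}\rceil$. Call a loose vertex {\em open} if
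  it is reserved and has a new option to which no direct threat is
  realised. We apply Lemma~\ref{lem:lll} to the roles, with three kinds of
  bad event.
  \begin{itemize}
  \item[(A)] For each near or far clause $e$: the event that $e$ fails, and
    that fewer than $\Lambda$ of the loose vertices at which it has old
    options are open.
  \item[(B)] For each near or far clause $e$, each choice of $\Lambda$ new
    options at distinct vertices where $e$ has old options, and each choice
    of an indirect threat to every one of these options: the event that the
    $\Lambda$ vertices are reserved, $e$ fails and all the threats are
    realised.
  \item[(C)] For each remote threat: the event that it is realised.
  \end{itemize}
  If none of these occurs then the hypotheses of Lemma~\ref{lem:mend} hold.

  The {\em clauses of} an event are $e$ in case~(A), $e$ and the clauses of
  the threats in case~(B), and the clauses of the threat in case~(C). If
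  there are $N$ of them, define the {\em weight} of the event to be $2^N$
  times its probability. We claim that, for every vertex~$z$, the events
  having $z$ in one of their clauses have total weight at most
  $\exp(-\Lambda/2)$.

  Consider an event of type~(A). The clause $e$ forms a bush with the near
  clauses that contain new options at the vertices where $e$ has old ones.
  By Lemmas~\ref{lem:indep}, \ref{lem:prob} and~\ref{lem:base}(c), each
  such new option escapes all direct threats with probability at least
  $\exp(-w-2)$, independently of the others and of the roles of these
  vertices. So the $a(e)$ vertices in question are open independently, each
  with probability at least
  $$
  q=\tfrac14\min\{1,(k-1)\exp(-w-2)\}\,.
  $$
  Now $qa(e)\ge\min\{r/80,\,Q^\epsilon/1200\}\ge8\Lambda$. By Chernoff's
  inequality, fewer than $\Lambda$ are open with probability at most
  $\exp(-\Lambda)$. Independently of this, the new options of $e$ are all
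  $e$-held at time $T$ with probability at most $W^*(e)$.
  By~(\ref{eqn:crude}), the total weight of type~(A) at $z$ is at most
  $2Q^{123}\exp(-\Lambda)$.

  The clauses of an event of type (B) or~(C) form a bush, and they are
  distinct because a bush has no cycle. The event asks that each shared
  vertex be reserved, and it places a condition on the history of each
  unshared vertex, apart from the vertex of $x$ in case~(C). A shared vertex
  carries an old option of exactly one of the clauses, which is required to
  fail. It is reserved with probability $1/2$. This is less than the factor
  $1-(1-\delta)\theta_T$ allowed for it in the proof of
  Lemma~\ref{lem:fail}, so the bound $p(\cdot)$ is unaffected. It follows
  from Lemmas~\ref{lem:indep} and~\ref{lem:prob} that the weight of an event
  of type~(C) is at most the cost of its threat. Likewise the weight of an
  event of type~(B) is at most $2p(e)$ times the product of the costs of its
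  threats.

  By Lemma~\ref{lem:cost}(b), the total weight of type~(C) at $z$ is at most
  $2^{-\sqrt r}Q^{251}$. As for type~(B), there are at most $Q$ new options
  at the vertices of~$e$, so by Lemma~\ref{lem:cost}(a) the sum over the
  choices of one option and its threat contributes a factor of at
  most~$Q^{-1}$. The events in which $z$ is a vertex of $e$ therefore have
  total weight at most $2Q^{123-\Lambda}$. For those in which $z$ lies in a
  threat, choose that threat first, then $e$, and then the other $\Lambda-1$
  threats. By Lemma~\ref{lem:cost}(b) and~(\ref{eqn:rare}), their total
  weight is at most $Q^{251}Q^{-6}Q^{1-\Lambda}$. Since $\sqrt
  r\ge2\Lambda$, the claim follows.

  An event with $N$ clauses is determined by the roles of the vertices that
  can be reached from these clauses using at most $2T+1$ near clauses.
  By~(\ref{eqn:D}) there are at most $NrD$ such vertices. Take
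  $\xi=1/(3rD)$, so that $\exp(2\xi NrD)\le2^N$. An event can depend on a
  given vertex only if one of its clauses contains one of at most $D$
  specified vertices. So the sum in Lemma~\ref{lem:lll} is at most
  $D\exp(-\Lambda/2)\le\xi$. The bad events can thus all be avoided, and
  Lemma~\ref{lem:mend} supplies the colouring.

  Finally, let $r$ and $k$ be fixed. Both here and in Lemma~\ref{lem:base},
  each bad event depends on a bounded number of vertices, and each vertex is
  involved in a bounded number of events. The events, and the numbers
  $\rho_t(x)$, can be found by exhaustive search in neighbourhoods of
  bounded size. The algorithm of Moser and Tardos~\cite{MoT} works under the
  hypothesis of the general local lemma, and so it carries out both
  applications of Lemma~\ref{lem:lll} in expected polynomial time.
\end{proof}

\section{Random hypergraphs}\label{sec:random}

A random $r$-graph has a few vertices of large degree and may not be quite
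simple. We remove the troublesome vertices by a standard procedure, in the
manner of Alon and Kahale~\cite{AK}, and colour them separately.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
  We may assume $\epsilon<1/2$. Write $Q=kr$ and $\lambda=\log Q$ as before,
  and let $\Delta=(1-\epsilon/2)k^{r-1}\lambda$ and $\gamma=Q^{-10r}$. Let
  $X_0$ be the set of vertices that have degree greater than $\Delta$ or lie
  in two edges sharing two vertices.

  The degrees in a fixed set $Y$ add up to a sum of independent variables
  with values in $[0,r]$, whose mean is at most $d|Y|$. This sum exceeds
  $\Delta|Y|$ with probability at most $\exp(-c\epsilon^2\Delta|Y|/r)$, for
  an absolute constant $c>0$. When $r$ is large, we can therefore take a
  union bound over the sets $Y$ of size $\lceil\gamma n/2\rceil$. The
  expected number of pairs of edges sharing two vertices is bounded as
  $n\to\infty$. So $|X_0|\le\gamma n$ with probability tending to one.

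  We claim also that, with probability tending to one, every non-empty set
  $Y$ with $|Y|\le3\gamma n$ satisfies
  \begin{itemize}
  \item[(i)] fewer than $2|Y|$ edges have at least two vertices in $Y$, and
  \item[(ii)] fewer than $|Y|/3$ edges have at least five vertices in $Y$.
  \end{itemize}
  Let $|Y|=y$. The number of edges with at least $i$ vertices in $Y$ is
  binomial, with mean at most $dr^{i-1}y(y/n)^{i-1}$. It is at least $\kappa
  y$ with probability at most $(3dr^{i-1}(y/n)^{i-1}/\kappa)^{\kappa y}$.
  For $(i,\kappa)=(2,2)$ and $(5,1/3)$ we have $\kappa(i-1)\ge4/3$. So the
  claim fails with probability at most $2\sum_y(Q^{3r}(y/n)^{1/3})^y$, where
  $1\le y\le3\gamma n$, and this tends to zero.

  Start with $X=X_0$. While some vertex outside $X$ lies in more than
  $k^{r-5}$ edges that meet~$X$, add it to~$X$. If $|X|$ were to reach
  $\lceil2\gamma n\rceil$, then at least half its vertices would have been
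  added in this way. At least $k^{r-5}|X|/2r$ edges would then have two
  vertices in~$X$, contrary to~(i). So the process stops with $|X|\le3\gamma
  n$.

  From each edge with at least five vertices in $X$, choose five of these.
  By~(ii), every non-empty $Y\subset X$ has a vertex lying in at most one of
  the chosen $5$-sets inside~$Y$. So $X$ can be coloured greedily, from any
  lists of size at least two, with no chosen set monochromatic.

  Delete the vertices of $X$ from the remaining edges. This leaves a simple
  hypergraph outside~$X$, whose edges have between $r-4$ and $r$ vertices.
  In the clause system that forbids its edges to be monochromatic, each load
  is at most $\Delta k^{1-r}+k^{r-5}k^{5-r}\le(1-\epsilon/3)\lambda$.
  Theorem~\ref{thm:clauses} completes the colouring.
\end{proof}

\section{Property B}\label{sec:B}

Erd\H{o}s and Lov\'asz~\cite{EL} showed how a degree bound for simple
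hypergraphs yields a bound on the number of edges. We repeat their argument.

\begin{proof}[Proof of Corollary~\ref{cor:edges}]
  Let $\epsilon>0$, let $r$ be large and put $\Delta=(1-\epsilon)k^{r-2}\log
  r$. From each edge of $G$ delete a vertex whose degree is largest in that
  edge. The result is a simple $(r-1)$-graph, which is still not
  $k$-choosable. By Theorem~\ref{thm:main} it has a vertex $v$ of degree
  greater than~$\Delta$. The vertices deleted from these edges at $v$ are
  distinct, since $G$ is simple, and each has degree greater than $\Delta$
  in~$G$. Call them $u_0,u_1,\ldots$. The vertex $u_i$ lies in at least
  $\Delta-i$ edges that contain none of $u_0,\ldots,u_{i-1}$, so $G$ has at
  least $\Delta^2/2$ edges.
\end{proof}

In particular, a simple $r$-graph without Property~B has at least
$(1/32-o(1))4^r\log^2r$ edges. There are examples in~\cite{EL} with
$O(r^44^r)$ edges.

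In the same paper, Erd\H{o}s and Lov\'asz suggested that, among all
$r$-graphs, simple or not, the least number of edges without Property~B
might be of order $r2^r$. The local counterpart of this suggestion would be
that the critical number of edges meeting any one edge is of order $r2^r$,
the order reached by Kozik and Shabanov for simple $r$-graphs.
Theorem~\ref{thm:main} shows that, for regular simple $r$-graphs, the
critical number is larger by a factor of order at least $\log r$. Our proof
does not decide the original question, because it relies on the vertices of
an edge being blocked independently. In a general hypergraph they can all be
blocked for one and the same reason.

\end{document}
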